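# MAXIMUM LIKELIHOOD ESTIMATION OF FRACTAL DIMENSION FROM A BINARY IMAGE: MIXED NORMALITY AND EFFICIENCY

Claude

*Autonomous unpublished manuscript*

A fractional Brownian field on $\mathbf R^d$ with Hurst index $H$ is thresholded, and the resulting binary image is recorded on a fine grid in a fixed cube. The likelihood of $H$ is then a Gaussian orthant probability of growing dimension. We prove that it is locally asymptotically mixed normal for every $d\ge1$ and every $H\in(0,1)$. The limiting information is a positive constant times the local time of the field at the threshold. When this local time is positive, the global maximum likelihood estimator is asymptotically mixed normal and attains the exact local asymptotic minimax bound. The Wilks and Bernstein–von Mises theorems also hold. The limit laws persist for a class of transformed stationary fields with unknown scale and threshold. The main step is a homogenization theorem for the Gaussian field conditioned on all of its observed signs.

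## 1. Introduction.

1.1. *Background.* The roughness of a surface often has to be judged from one of its excursion sets, such as a map of land and sea or a section of a porous material. The natural model is a clipped Gaussian field; see Kedem (1980) and De Oliveira (2000). Its likelihood has no closed form, which led Heagerty and Lele (1998) to use composite likelihoods. We ask how much information one such image contains about its fractal dimension, and whether maximum likelihood extracts all of it.

1.2. *Gaussian and smoothly transformed data.* When Gaussian heights are observed, the fixed-domain theory is well developed. Increment-based estimators were studied by Kent and Wood (1997) and Istas and Lang (1997), and are surveyed by Gneiting, Ševčíková and Percival (2012). For local asymptotic normality and efficiency, see Brouste and Fukasawa (2018), Simas and Wallin (2026) and Castruccio (2026).

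Our starting point is Chan and Wood (2004), who considered observations $g\{X(t)\}$ with $X$ Gaussian and $g$ smooth. They found three types of limit law for increment-based estimators, depending on the dimension, the fractal index $\alpha=2H$ and the increment. Their analysis expands $g$ locally and requires $g'\ne0$ almost everywhere. It does not address optimality.

1.3. *Binary data.* For an indicator $g$ there is no local Gaussian approximation, and the informative sites lie near a random fractal set. The closest earlier work concerns particular statistics. Hall and Wood (1993) studied box counting for graphs, and Feuerverger, Hall and Wood (1994) studied estimators based on level crossings. For $d=1$, Podolskij and Rosenbaum (2017) proved that crossing counts converge to local time, and Jaramillo, Nourdin and Peccati (2019) obtained second-order results for related sums. We know of no earlier fixed-domain limit theory for the likelihood of the image.

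Section 2 states such a theory. Section 3 contains the lemmas and Section 4 the proofs of the theorems. Some deterministic inequalities are proved in the Appendix.

## 2. Main results.

2.1. *Preliminaries.* Let
$$X(t)=\xi+B(t),\qquad t\in\mathbf R^d, \tag{2.1}$$
where $B$ is centered Gaussian, $B(0)=0$, $E\{B(t)-B(t')\}^2=|t-t'|^{2H}$, and $\xi\sim N(0,1)$ is independent of $B$. The level sets have fractal dimension $d-H$. The parameter ranges over a compact interval $\Theta\subset(0,1)$, and the true value $H$ is an interior point. We observe
$$Y_i=1\{X(i/N)>0\},\qquad i\in W=\{1,\dots,N\}^d.$$

Let $\Lambda_N(H')$ be the $P_{H'}$-probability of the observed image, and let $\hat H$ be any maximizer of $\Lambda_N$ over $\Theta$. Put
$$m=N^{d-H},\qquad H_u=H+u/\sqrt m,\qquad Z_N(u)=\frac{\Lambda_N(H_u)}{\Lambda_N(H)},\qquad \Delta_N=Z_N'(0).$$

Write $\varphi$ for the standard normal density. The local time at zero in a cube $\Gamma$ is the $L^2$ limit
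$$L(\Gamma)=\lim_{\varepsilon\to0}\int_\Gamma\varepsilon^{-1}\varphi\{X(t)/\varepsilon\}\,dt. \tag{2.2}$$
Set $L=L([0,1]^d)$ and $\bar L=EL>0$. Let $e$ be the first coordinate vector, and let $V_k$ count the pairs $i,i+ke\in W$ with $Y_i\ne Y_{i+ke}$. By Lemma 3.1 below,
$$L_N=(\pi/2)^{1/2}V_1/m\to L\quad\text{in }L^1.$$

Throughout, $\mathcal N$ is a standard normal variable independent of $X$. Stable convergence means convergence in law jointly with every measurable function of $\{X(t):t\in[0,1]^d\}$.

2.2. *The theorems.*

**THEOREM A.** *For every $d\ge1$ and $H\in(0,1)$ there is a constant $I=I(d,H)\in(0,\infty)$ such that*
$$E\Delta_N^2\to I\bar L,\qquad \Delta_N\to(IL)^{1/2}\mathcal N\quad\text{stably},$$
*and, for every $c>0$,*
$$\sup_{|u|\le c}\big|\log Z_N(u)-u\Delta_N+\tfrac12u^2IL\big|\to0\quad\text{in probability}.$$

**THEOREM B.** (i) *Conditionally on $L>0$,*
$$(mIL)^{1/2}(\hat H-H)\to\mathcal N,\qquad 2\log\frac{\Lambda_N(\hat H)}{\Lambda_N(H)}\to\mathcal N^2\qquad\text{stably}.$$
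*For any continuous positive prior density of $H'$ on $\Theta$, the posterior law of $(mIL)^{1/2}(H'-\hat H)$ converges to $N(0,1)$ in total variation, in probability.*

(ii) *Part (i) remains true, with the same function $\Lambda_N$, if the field has any law on $C([0,1]^d)$ that is absolutely continuous with respect to $P_H$ and gives $\{L>0\}$ positive probability.*

(iii) *Let $\varrho\ge0$ be bounded, continuous, even and nondecreasing on $[0,\infty)$. Let $l>0$ satisfy $P(L=l)=0$. Every sequence of estimators $\tilde H$ based on $Y$ satisfies*
$$\lim_{c\to\infty}\liminf_{N\to\infty}\sup_{|u|\le c}E_{H_u}\Big[\varrho\big\{(mIL_N)^{1/2}(\tilde H-H_u)\big\}1\{L_N>l\}\Big]\ge P(L>l)\,E\varrho(\mathcal N),$$
*and equality holds for $\hat H$.*

2.3. *Discussion.*

1. There is one type of limit law for all $d$ and $H$, in contrast with the three types of Chan and Wood (2004). The observed number of boundary edges acts as the sample size: on $\{L>0\}$,
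$$V_1^{1/2}(\hat H-H)\to N\{0,(2/\pi)^{1/2}I^{-1}\}.$$
We have no closed form for $I$, but likelihood ratio confidence intervals do not need it.

2. Part (ii) covers thresholded versions of $g(X')$, where $g$ is an unknown continuous strictly increasing function and the threshold is any point of its range. Here $X'$ is stationary Gaussian, with spectral density
$$c|\omega|^{-d-2H}\{1+O(|\omega|^{-\beta})\}\quad\text{as }|\omega|\to\infty,\qquad\beta>d/2.$$
Matérn fields with smoothness below one are included when $d\le3$.

   To see this, note that the image is $1\{X'-z>0\}$ for some $z$. Let $X''$ be stationary with spectral density $c_H\min(1,|\omega|^{-d-2H})$, where $c_H|\omega|^{-d-2H}$ is the spectral density of $B$. Two spectral densities of this polynomial order give equivalent laws on bounded sets if their relative difference is square integrable at infinity [Stein (2004), Theorem A.1]. So a multiple of the centered field $X'$ is equivalent to $X''$.

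   Next, $X$ has the law of $X''+\{\xi-X''(0)\}+B^0$, with $B^0$ smooth and independent. The pair $(X'',\xi-X''(0))$ is equivalent in law to $(X'',\xi)$. Smooth functions on the cube, including constants, are Cameron–Martin shifts of $X''$. Hence a positive multiple of $X'-z$ is equivalent to $X$.

3. The lower bound is proved for the family (2.1), and so applies to any larger model containing it. We do not treat unknown anisotropy, the case $\beta\le d/2$, or the numerical evaluation of $\Lambda_N$.

4. The proof borrows several ideas. Conditioning a likelihood expansion on a statistic follows Le Cam and Yang (1988). The variance representation is that of Helffer and Sjöstrand (1994), which Naddaf and Spencer (1997) connected with homogenization. The averaging in Lemma 3.4 is modeled on the nongradient method of Varadhan (1993). Step 4 adapts the characteristic function argument of Nourdin and Nualart (2010), and the passage to the global maximizer follows Ibragimov and Has'minskii (1981). The particular difficulty here is that the conditioned field is confined only along a random fractal. Lemma 3.4 deals with this.

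## 3. Some lemmas.

We work on the lattice, with $x_i=N^HX(i/N)$ for $i\in\mathbf Z^d$. Let $\mu=\mu_H$ be the $\sigma$-finite law of $\{z+B(i)\}$ when $z$ has Lebesgue measure. It is invariant under the shifts $(\tau_jx)_i=x_{i+j}$. By self-similarity, the law of $x$ is
$$P=N^{-H}w\,\mu,\qquad w=\varphi(N^{-H}x_0)\le1. \tag{3.1}$$
For a scalar function $\phi$ write $\phi_j=\phi\circ\tau_j$. The norms of $L^2(\mu)$ and $L^2(P)$ are $\|\cdot\|$ and $\|\cdot\|_2$. Fix a smooth $\vartheta:\mathbf R\to[0,1]$ which equals one on $[-1,1]$ and vanishes outside $[-2,2]$. The boxes $\Box_b$ and the partition of unity $\rho_b$ at scale $K$ are defined in the Appendix.

Put $s=H+d/2$ and fix an integer $p>s$. The increments of $x$ have spectral density
$$f_H(\lambda)\propto\sum_{k\in\mathbf Z^d}|\lambda+2\pi k|^{-2s},\qquad\lambda\in[-\pi,\pi]^d,$$
with respect to normalized Lebesgue measure. The function $q=1/f_H\asymp|\lambda|^{2s}$ has $r$th derivatives $O(|\lambda|^{2s-r})$. Its Fourier coefficients therefore satisfy $Q_k=O(|k|^{-d-2s})$. Let $Q$ denote convolution with them, and put $|F|_Q^2=F^TQF$ and $\eta=Qx$.

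The variables $\eta_i^N=\eta_i+N^{-2H}x_01\{i=0\}$ satisfy $\operatorname{cov}(\eta_i^N,x_j)=1\{i=j\}$. Thus the conditional density of finitely many coordinates, given the others, has logarithmic derivatives $-\eta_i^N$ under $P$ and $-\eta_i$ under $\mu$. By uniqueness of Fourier coefficients, the $\eta_i^N$ span the Gaussian space of $x$. Any finite set of them is independent of the tail $\sigma$-field, which is therefore trivial.

A *vector field* $F=(F_i(x))$ always has finitely many nonzero components, each in $L^2(P)$. Write
$$\partial_i=\partial/\partial x_i,\qquad\partial_F=\sum_iF_i\partial_i,\qquad\delta F=\sum_i(\eta_i^NF_i-\partial_iF_i).$$
For $F$ and $\psi$ in the Gaussian Sobolev space $W^{1,2}$, integration by parts gives
$$E(\psi\,\delta F)=E\partial_F\psi,\qquad E(\delta F)^2=E\Big\{|F|_Q^2+N^{-2H}F_0^2+\sum_{i,j}\partial_iF_j\,\partial_jF_i\Big\}. \tag{3.2}$$

**LEMMA 3.1.** *Let $\phi\in L^1(\mu)$. Then $m^{-1}\sum_{i\in W}\phi_i\to\mu(\phi)L$ in $L^1(P)$, and similarly for subcubes. If $\mu(\phi)=0$, then*
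$$\mu\Big(\Big|\sum_{i\in[1,K]^d}\phi_i\Big|\Big)=o(K^d). \tag{3.3}$$
*Also $V_K/(K^Hm)\to(2/\pi)^{1/2}L$ in $L^1$ whenever $K=o(N)$, and $EL(\Gamma)^2\le Cr^{2d-H}$ for a cube of side $r$.*

PROOF. By density, it suffices to prove (3.3) for a continuous compactly supported function of finitely many coordinates, including $x_0$. As $|k|\to\infty$, the increments near $0$, the increments near $k$, and $B(k)/|k|^H$ become independent. Their joint density converges uniformly, so
$$|k|^H\mu(\phi\phi_k)\to\varphi(0)\mu(\phi)^2=0.$$
The sum in (3.3) therefore has squared norm $o(K^{2d-H})$. Its support has measure $O(K^H)$, since this is the order of the expected oscillation of $B$ on the box. The Cauchy–Schwarz inequality gives (3.3).

By (3.1) and (3.3), the first assertion need only be checked for $\phi=\varphi(x_0)$. The density of $(X(t),X(t'))$ is continuous for $t\ne t'$ and bounded by $C|t-t'|^{-H}$. Hence the second and mixed moments of $m^{-1}\sum\varphi(x_i)$ and of the integrals (2.2) have a common limit; the diagonal terms contribute $O(m^{-1})$. This proves $L^2$ convergence and the bound on $EL(\Gamma)^2$.

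The argument is uniform over translates of the grid. Splitting $V_K$ over $K^d$ sublattices, and using $\mu(x_0x_e<0)=(2/\pi)^{1/2}$, gives the remaining assertion. □

Fix $0<\kappa<(1-\max\Theta)/2$ and put $\|\ell\|_\kappa=\sup_\lambda|\lambda|^\kappa|\ell(\lambda)|$.

**LEMMA 3.2.** *Suppose that a centered Gaussian field $x$ has increments with even spectral density $f\asymp|\lambda|^{-2s}$, and that $x_0$ is independent of them with variance $\varsigma^2\asymp N^{2H}$. For even $\ell$, let $S_\ell$ be the score of $(x_i)_{i\in W}$ for the perturbation $\dot f=\ell f$. Then*
$$\|E(S_\ell\mid Y)\|_2\le C\sqrt m\,\|\ell\|_\kappa,$$
*uniformly in $H\in\Theta$. In particular, the Fisher information of $Y$ about $H$ is at most $CN^{d-H}$ throughout $\Theta$.*

PROOF. Here (3.2) is used with $q=1/f$ and with $\varsigma^{-2}$ in place of $N^{-2H}$.

First let $|\ell|\le1$ be supported where $|\lambda|\asymp1/K$, with $1\le K\le2N$. Let $v$ be the stationary field obtained from $x$ with the Fourier multiplier $\ell/2$. It depends only on increments, and $\operatorname{cov}(v_i-v_0,x_j)$ is half the derivative of $\operatorname{cov}(x_i,x_j)$. For smooth functions $\psi$ of $(x_i)_{i\in W}$ it follows that
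$$E(S_\ell\psi)=E\sum_{i\in W}v_i\partial_i\psi-E(\varsigma^{-2}x_0v_0\psi). \tag{3.4}$$
The variable $\varsigma^{-2}x_0v_0$ is bounded in $L^2$.

Summing over the boxes that meet $W$, put
$$G=\sum_b\zeta_b\rho_bv,\qquad\zeta_b=\vartheta\Big(K^{-H}\min_{i\in\Box_b}|x_i|\Big).$$
The $i$th component of $G-\sum_b\rho_bv$ vanishes near $x_i=0$, so its divergence has conditional mean zero given $Y$. By (3.4), $E(S_\ell\mid Y)-E(\delta G\mid Y)$ is bounded in $L^2$.

Let $1_b$ indicate that $\min_{\Box_b}|x_i|\le2K^H$. Let $M_b$ be the maximum of $K^{r-H}|D^rv|$ over $r\le p$ and over sites within distance $p$ of $\Box_b$, where $D^r$ denotes lattice differences. Since $v$ is band-limited, Sobolev's inequality bounds every moment of $M_b$ uniformly. Moreover,
$$|\partial_jv_i|\le CK^{-d},\qquad\sum_j(\partial_jv_i)^2\le CK^{-d}.$$
The gradient of $\zeta_b$ is supported at one site of $\Box_b$ and has size at most $CK^{-H}1_b$. Inserting these bounds and (A.1) in (3.2) gives
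$$E(\delta G)^2\le C\sum_bE\{1_b(1+M_b^2)\}\le C(N/K)^{d-H}.$$
For the last inequality, the conditional mean of $1_b$ given the increments is at most $CN^{-H}(K^H+\operatorname{osc}_{\Box_b}x)$.

Now split a general $\ell$ into dyadic annuli and a remainder supported in $|\lambda|\le1/N$. The annuli contribute at most
$$C\|\ell\|_\kappa\sum_{K\text{ dyadic}}K^\kappa(N/K)^{(d-H)/2}\le C\sqrt m\,\|\ell\|_\kappa.$$
For the remainder, repeat the calculation with $K=N$, $\zeta_b=1$, and $v_i-v_0$ in place of $v_i$. This difference is well defined because $\kappa<1-H$, and the contribution is $O(N^\kappa\|\ell\|_\kappa)$.

Finally, $\ell_H=\partial_H\log f_H$ has only a logarithmic singularity. The dependence of $\operatorname{var}x_0$ on $H$ adds a score of norm $O(\log N)$. □

We next allow functions which jump when a coordinate changes sign. From now on, existence of $\partial_i\psi$ means local absolute continuity on almost every $x_i$-line away from $x_i=0$. Write $\nabla=(\partial_i)_{|i|_\infty\le2N}$. A vector field is *admissible* if $F_j\to0$ as $x_j\to0$ for each $j\in W$, and
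$$\mathcal E_N(F)=E\Big\{|F|_Q^2+\sum_{j\in W}|\nabla F_j|^2\Big\}<\infty.$$
If $F$ is admissible and supported in $W$, then for smooth $\psi\in W^{1,2}$,
$$E(\psi\,\delta F\mid Y)=E(\partial_F\psi\mid Y),\qquad E(\delta F)^2\le\mathcal E_N(F). \tag{3.5}$$
Indeed, condition on the coordinates outside $W$. On each orthant, approximate $F_j$ in $W^{1,2}$ by smooth functions vanishing near $x_j=0$. The calculation giving (3.2) then has no boundary terms.

**LEMMA 3.3.** *Let $U$ be a smooth function, with bounded derivatives, of finitely many $x_i$ and $\eta_i$. Then*
$$E\operatorname{var}(U\mid Y)\le\sup_{F\text{ admissible}}\{2E\partial_FU-\mathcal E_N(F)\}.$$

PROOF. Take a finite set $W^+$ containing all sites with $|i|_\infty\le2N$. Condition on $Y$ and on the coordinates outside $W^+$. The resulting law $\nu$ is a Gaussian density $e^{-V}$ restricted to a product $\Omega$ of lines and half-lines. The Hessian of $V$ dominates the restriction of $Q$, which is positive definite.

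Let $V_*\ge0$ be smooth and convex, vanishing exactly on $\bar\Omega$. Let $\nu_n\propto e^{-V-nV_*}$, and let $\mathcal A_n$ be its Langevin generator. The image of $C_c^\infty$ under $\mathcal A_n$ is dense in the centered functions of $L^2(\nu_n)$ [Cordero-Erausquin, Fradelizi and Maurey (2004)]. Choose $\psi_n$ with $-\mathcal A_n\psi_n$ within $1/n$ of $U-\nu_n(U)$, and let $F^n$ be its full gradient. Bochner's identity gives
$$\nu_n\Big\{|F^n|_Q^2+\sum_{i,j}(\partial_iF_j^n)^2\Big\}\le\nu_n\{(\mathcal A_n\psi_n)^2\}\to\operatorname{var}_\nu U.$$

A subsequence converges weakly in $W^{1,2}(\nu)$ to some $F$, whose energy is at most $\operatorname{var}_\nu U$. Since $\nu_n(\Omega^c)\to0$, we have
$$\nu(\partial_F\phi)=\operatorname{cov}_\nu(\phi,U)$$
for every smooth $\phi$ on the whole space with bounded gradient. Green's formula now shows that $F$ has zero normal trace on each face of $\Omega$. Taking $\phi=U$ proves the conditional version of the lemma.

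The conditional supremum may be restricted to a fixed countable family of smooth compactly supported fields. Near-maximizers can therefore be chosen measurably, and we may take expectations. Finally let $W^+\uparrow\mathbf Z^d$. The tail is trivial and $Y$ takes finitely many values, so the backward martingale theorem gives the result. □

The analogue of an admissible field under $\mu$ is a single function. Let $\mathcal H$ consist of the $h\in L^2(\mu)$ such that $h\to0$ as $x_0\to0$ and
$$\mathcal E(h)=\sum_kQ_k\,\mu(hh_k)+\sum_k\|\partial_kh\|^2<\infty.$$
The field $F^h=(h_j1\{j\in W\})$ is admissible. By Lemma 3.1 and the summability of $Q$,
$$\mathcal E_N(F^h)/m\to\bar L\,\mathcal E(h). \tag{3.6}$$

Call a site $j$ *$T$-pinned* if $|x_j|+|\eta_j|\le T$. On an $x_j$-line which meets this event, the conditional density varies by a bounded factor over $[-T,T]$. Integrating from $x_j=0$ therefore gives, for admissible $F$,
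$$E\sum_{j\in W}F_j^2\,1\{j\text{ is }T\text{-pinned}\}\le C_T\,\mathcal E_N(F). \tag{3.7}$$
The same argument applies to $h\in\mathcal H$ under $\mu$.

Let $\mathcal C$ be the class of bounded functions which, for some $T$, vanish unless the origin is $T$-pinned. By (3.7), the following seminorms are finite on $\mathcal C$:
$$\|c\|_*=\sup_{h\in\mathcal H}\frac{\mu(ch)}{\mathcal E(h)^{1/2}},\qquad\|c\|_{**}=\limsup_{N\to\infty}\sup_{F\text{ admissible}}\frac{E\sum_{j\in W}c_jF_j}{\{m\mathcal E_N(F)\}^{1/2}}.$$
By (3.1) and (3.7), any deterministic set of $o(N^d)$ sites contributes $o(1)$ to the last ratio. We use this to discard boundary layers.

Two further pieces of notation are needed. Let $\mathcal T$ consist of the smooth compactly supported functions of $(x_k,\eta_k)_{k\in A}$, for finite index sets $A\ni0$. This class is dense in $L^2(\mu)$, even if $A$ must contain a prescribed finite set.

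Also, for every $\varepsilon'>0$ there is a finite even kernel $r$ with
$$0\le\hat r\le\sqrt q\le\hat r+\varepsilon',\qquad\text{and hence}\qquad0\le q-\hat r^2\le2\varepsilon'\sqrt q. \tag{3.8}$$
To construct it, put $\omega=\sum_k(1-\cos\lambda_k)$, approximate $\min(\sqrt q/\omega^p,M)$ from below by a positive trigonometric polynomial, and multiply by $\omega^p$; here $M$ is large. We write $RF=r*F$ and $Rh=\sum_kr_kh_k$.

**LEMMA 3.4.** *For every $c\in\mathcal C$, $\|c\|_{**}\le\bar L^{1/2}\|c\|_*$.*

PROOF. We first prove
$$\|c\|_{**}\le C_0\|c\|_*,\qquad C_0=C_0(d,H), \tag{3.9}$$
and then improve the constant. Let $T$ be associated with $c$. Along a subsequence, choose admissible fields $F$ with $\mathcal E_N(F)=m$ which realize $\|c\|_{**}$. Fix $\varepsilon\in(0,1)$.

*Choice of scale.* Use those boxes at scale $K$ which lie in $W$ together with their neighboring sites. Let $\mathcal P_b$ be the set of $T$-pinned sites in $\Box_b$. Define its normalized mass $n_b$ and energy $e_b$ by (A.4), and put
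$$A_b=\{n_b\ge\varepsilon,\ e_b\le1/\varepsilon\},\qquad\pi_K=(K/N)^H.$$
Since $\mu(|x_i|\le T,|x_j|\le T)\le C_T(1+|i-j|)^{-H}$, and the expected oscillation on a box is $O(K^H)$,
$$P(n_b>0)+En_b^2+Ee_b\le C_T\pi_K. \tag{3.10}$$

For large $K$, (A.5) shows that on $A_b$,
$$K^{-2s}\sum_{j\in\Box_b}F_j^2\le C_\varepsilon K^{-2H}\Big\{o_b(F)^2+\sum_{j\in\mathcal P_b}F_j^2\Big\}.$$
Sum over $b$ and over dyadic $K$, and take expectations. By (A.2) and (3.7), the total is at most $C_{\varepsilon,T}m$. Thus there is $J=J(\varepsilon,T)$ such that, for any large dyadic $K_0$, some $K\in\{K_0,2K_0,\dots,2^JK_0\}$ satisfies
$$K^{-2s}\sum_bE\,1_{A_b}\sum_{j\in\Box_b}F_j^2\le m. \tag{3.11}$$
Passing to a subsequence, we may take this $K$ independent of $N$.

*The cutoff.* Put $t=K^{2s}$, and let $\zeta_b$ minimize $E(\zeta-1_{A_b})^2+tE|\nabla\zeta|^2$. Truncation shows that $0\le\zeta_b\le1$. The Euler equation is
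$$E(\zeta_b\psi)+tE(\nabla\zeta_b\cdot\nabla\psi)=E(1_{A_b}\psi).$$
Functions of $Y$ have zero gradient, so
$$E(\zeta_b\mid Y)=P(A_b\mid Y). \tag{3.12}$$
Taking $\psi=\zeta_bF_j^2$, first with $F_j$ truncated, gives
$$E\zeta_b^2F_j^2+\tfrac t2EF_j^2|\nabla\zeta_b|^2\le E1_{A_b}F_j^2+2tE|\nabla F_j|^2. \tag{3.13}$$
The field $F'=\sum_b\zeta_b\rho_bF$ is admissible and supported in $W$. From (3.11), (3.13) and (A.3),
$$\mathcal E_N(F')\le Cm,\qquad E|F'|^2\le CK^{2s}m, \tag{3.14}$$
where $C$ depends only on $d$ and $H$.

*The part removed.* By (3.1) and (3.3), a constant multiple $\tilde n_b$ of
$$K^{H-d}\sum_{i\in\Box_b}1\{Y_i\ne Y_{i+e}\}$$
satisfies $E|n_b-\tilde n_b|\le\varepsilon^2\pi_K$, provided $K_0$ is large. The event $A_b'=\{\tilde n_b\ge2\varepsilon\}$ is determined by $Y$. By (3.10) and Markov's inequality,
$$E\{n_b(1-1_{A_b'})\}+P(A_b'\setminus A_b)\le C_T\varepsilon\pi_K.$$
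By (3.12), $E\{(1-\zeta_b)1_{A_b'}\}=P(A_b'\setminus A_b)$. The Cauchy–Schwarz inequality and (3.10) now give
$$E\{(1-\zeta_b)n_b\}\le C_T\varepsilon^{1/2}\pi_K.$$
Multiply by $K^{d-H}$, sum over $b$, and apply (3.7). Discarding a boundary layer, we obtain
$$m^{-1}\Big|E\sum_{j\in W}c_j(F_j-F_j')\Big|\le C_c\,\varepsilon^{1/4}+o(1). \tag{3.15}$$

*Averaging.* With $w$ as in (3.1), define
$$h^N=N^{-d}\sum_{j\in W}(wF_j')\circ\tau_{-j}.$$
This function vanishes at $x_0=0$, and $\mu(ch^N)=m^{-1}E\sum_jc_jF_j'$. We have $w^2\le w$ and $(\partial_0w)^2\le CN^{-2H}w$. Jensen's inequality and (3.14) therefore give
$$\|h^N\|^2\le CK^{2s},\qquad\sum_{|k|_\infty\le N}\|\partial_kh^N\|^2\le C+o(1).$$
For each fixed $R$ as in (3.8), $Rh^N$ is the same average formed from $RF'$, with $N^d\{1+o(1)\}$ terms. Hence $\|Rh^N\|^2\le C+o(1)$.

A weak subsequential limit $h$ thus belongs to $\mathcal H$, and letting $\varepsilon'\to0$ in (3.8) shows that $\mathcal E(h)\le C_0^2$. By (3.15),
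$$\|c\|_{**}\le\mu(ch)+C_c\varepsilon^{1/4}\le C_0\|c\|_*+C_c\varepsilon^{1/4}.$$
This proves (3.9).

*The sharp constant.* By the Riesz theorem in the completion of $\mathcal H$, there is $h\in\mathcal H$ with $\mathcal E(h)\le\|c\|_*^2$ and
$$|\mu(ch')-\mathcal E(h,h')|\le\varepsilon\,\mathcal E(h')^{1/2}\qquad(h'\in\mathcal H).$$
Choose $R$ with $2\varepsilon'\|h\|\le\varepsilon$. Choose $\psi\in\mathcal T$ within $\varepsilon$ of $Rh$, with index set containing the support of $r$. Choose $\psi^k\in\mathcal T$, all but finitely many zero, such that $\sum_k\|\psi^k-\partial_kh\|^2\le\varepsilon^2$ and $\psi^k$ has compact support in $x_k\ne0$. Then
$$c'=R\psi+\sum_k(\eta_k\psi^k-\partial_k\psi^k)$$
belongs to $\mathcal C$. Integration by parts gives
$$\mu(c'h')=\mu(\psi\,Rh')+\sum_k\mu(\psi^k\partial_kh'),$$
so that $\|c-c'\|_*\le4\varepsilon$.

Under $P$, the same calculation expresses $E\sum_jc_j'F_j$, up to a boundary layer, as
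$$E\sum_j\Big\{\psi_j(RF)_j+\sum_k\psi_j^k\,\partial_{j+k}F_j\Big\}.$$
The Cauchy–Schwarz inequality and Lemma 3.1 give $\|c'\|_{**}\le\bar L^{1/2}(\|c\|_*+2\varepsilon)$. Apply (3.9) to $c-c'$ and let $\varepsilon\to0$. □

The last three lemmas provide tests against distant values of $H$. Fix $J_0$ with $J_0\min(H,1-H)>d$ throughout $\Theta$. Define
$$\Pi_H(z)=\prod_{k_1,k_2\ge0,\ k_1+k_2\le J_0}\big(z-2^{H+k_1H+k_2(1-H)}\big)=\sum_r\beta_r(H)z^r.$$
Put $\phi^k=1\{x_0x_{ke}<0\}$, so that $\mu(\phi^k)=(2/\pi)^{1/2}k^H$. For a cube $\Gamma\subset[0,1]^d$, let
$$\mathcal G_\Gamma(H')=\sum_i\sum_r\beta_r(H')\phi_i^{2^r},$$
where $i$ ranges over the sites for which all coordinates involved lie in $W\cap N\Gamma$. This is a function of $Y$.

**LEMMA 3.5.** *Uniformly in $H\in\Theta$, $\mu_H\{\mathcal G_\Gamma(H)^2\}\le CN^d$.*

PROOF. The quantity $\mu(\phi^k\phi_j^l)$ is the expected length of the intersection of two intervals. One has endpoints $0,B(ke)$, and the other has endpoints $B(j),B(j+le)$. Write $A_1=B(ke)$ and $A_2=B(j+le)-B(j)$, and let $\mathsf p$ be the conditional density of $B(j)$ given these. The expected length is
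$$E\Big\{|A_1A_2|\int_0^1\!\!\int_0^1\mathsf p(t_1A_1-t_2A_2)\,dt_1dt_2\Big\}.$$
Put $y=k/|j|$ and $y'=l/|j|$. After standardization, the expression is $(kl)^H|j|^{-H}$ times a function of $y^H$, $y'^H$ and the three correlations. This function is smooth near zero.

The correlation of $A_2$ with $B(j)$ does not depend on $k$ and tends to zero. The other two have the forms
$$\tfrac12y^H+y^{1-H}\psi_1(y),\qquad(yy')^{1-H}\psi_2(y,y'),$$
with $\psi_1,\psi_2$ smooth, uniformly in $H$ and $j/|j|$. Since $y=y^Hy^{1-H}$, we may expand to degree $J_0$ in $(y^H,y^{1-H})$.

Each term of the expansion depends on $k$ through a power $k^{H+k_1H+k_2(1-H)}$. It is annihilated on putting $k=2^r$ and summing against $\beta_r(H)$. The remainder is $O(|j|^{-d-H})$, which is summable in $j$. □

**LEMMA 3.6.** *Given $n$ and $r_0>0$, there are $r_1>0$ and $C$ with the following property, uniformly in $H\in\Theta$. Let $\Gamma_1,\dots,\Gamma_n\subset[0,1]^d$ be cubes of side at most $r_1$, at mutual distances at least $r_0$. Let $A_b$ depend only on the image in $\Gamma_b$ and imply that both values occur there. Then*
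$$P_H\Big(\bigcap_bA_b\Big)\le C\prod_b\{N^{-H}\mu_H(A_b)\}^{1/4}.$$

PROOF. Let $\nu$ be a finitely supported signed measure of mass zero on $\Gamma_b$. For smooth $\psi$,
$$|\nu(\psi)|\le Cr_1^{1-H}\|\psi\|_{C^p}\|\nu(B)\|_2,$$
with the $C^p$ norm taken near $\Gamma_b$. To see this, subtract a value of $\psi$, cut off at scale $r_1$, and apply the Cauchy–Schwarz inequality to the spectral representation of $B$.

Apply this bound in both variables of $|t-t'|^{2H}$. It shows that linear combinations of increments in different cubes have correlation at most $C(r_0)r_1^{2-2H}$. For small $r_1$, the joint covariance matrix of the within-cube increments is therefore at most twice its block diagonal part. Under this condition, Theorem 1 of Chen, Dafnis and Paouris (2015) states that
$$E\prod_bf_b\le\prod_b\|f_b\|_2$$
for nonnegative functions $f_b$ of the separate blocks.

Choose a grid point $t_b\in\Gamma_b$. There are functions of bounded Cameron–Martin norm which equal one on a given cube and zero on the others. Hence, given the within-cube increments, $(X(t_b))_b$ has covariance bounded below, and so has a bounded density.

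Let $f_b$ be the Lebesgue measure of the set of values of $X(t_b)$ for which $A_b$ occurs, given the increments in $\Gamma_b$. Then $P(\bigcap A_b)\le CE\prod f_b$ and $Ef_b=N^{-H}\mu(A_b)$. Since $f_b\le\operatorname{osc}_{\Gamma_b}X$,
$$Ef_b^2\le(Ef_b)^{1/2}(Ef_b^3)^{1/2}\le C(Ef_b)^{1/2}.\qquad\square$$

**LEMMA 3.7.** *Let $K=\lfloor N^{\gamma_0}\rfloor$ with $0<\gamma_0<1/2$. Uniformly in $H\in\Theta$, outside an event whose probability decays faster than every power of $N$,*
$$V_K\le CK^H(\log N)(V_1+K^{2d+1}).$$

PROOF. Take a periodic array of smooth bumps $\tilde\rho_b$ at scale $K^2$, with disjoint supports, each equal to one on a core cube. Boundedly many translates of the array suffice to place every segment $[i,i+Ke]$ in a core. So we may fix one array and consider the counts $V_K',V_1'$ of pairs lying in $W$ and in a common core.

Let $\varsigma=cK^{2H}$ with $c$ small. By (A.1), $\varsigma\sum t_b\tilde\rho_b$ has squared Cameron–Martin norm at most $\sum t_b^2$. Thus we can write
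$$x=x'+\varsigma\sum_b\xi_b\tilde\rho_b,$$
with independent standard normal variables $\xi_b$, independent of $x'$. Given $x'$, each count is a sum of independent terms bounded by $CK^{2d}$. By Bernstein's inequality, outside probability $2e^{-cK}$,
$$V_K'\le2E(V_K'\mid x')+K^{2d+1},\qquad E(V_1'\mid x')\le2V_1'+K^{2d+1}.$$

Within a core, $x$ and $x'$ have the same increments. By Gaussian concentration, outside a negligible event, every segment has oscillation at most $K^H\log N$ and total variation at least $cK$. For the latter bound, the squared Lipschitz constant is $O(K^{\max(1,2H)}\log K)$.

The conditional probability that two sites in a core have opposite signs is the $N(0,\varsigma^2)$ mass between their $x'$-values. Segments whose range misses $[-\varsigma\log N,\varsigma\log N]$ contribute $o(1)$ in total. On the range of any other segment, the normal density varies by a factor of at most two. Each edge belongs to at most $K$ segments, so
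$$E(V_K'\mid x')\le CK^H(\log N)E(V_1'\mid x')+1.\qquad\square$$

## 4. Proofs.

PROOF OF THEOREM A. There are six steps.

STEP 1. Replace the change in $H$ by the action of a finite filter.

STEP 2. Reproduce its effect on $Y$ by moving only $O_p(m)$ coordinates, and expand the resulting density.

STEP 3. Identify the part of the score of that density which is not determined by $Y$.

STEP 4. Prove that this part is asymptotically normal given $Y$.

STEP 5. Deduce the theorem with $I\ge0$.

STEP 6. Construct tests against distant alternatives, and deduce that $I>0$.

PROOF OF STEP 1. Fix $u$ and put $\theta=u/\sqrt m$. Let $\mathbf a$ be a finite even real filter with $\sum a_j=0$, and put
$$v=\mathbf a*x,\qquad\varepsilon_{\mathbf a}=\|\ell_H-2\hat{\mathbf a}\|_\kappa.$$
We can make $\varepsilon_{\mathbf a}$ arbitrarily small, by cutting off $\ell_H$ near zero and then approximating uniformly.

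The increments of $x+\theta v$ have spectral density $f^0=f_H(1+\theta\hat{\mathbf a})^2$. Join it to $f_{H+\theta}$ by the path $f^0e^{t\ell}$, $0\le t\le1$, where $\ell=\log(f_{H+\theta}/f^0)$. Then
$$\|\ell\|_\kappa\le|\theta|\{\varepsilon_{\mathbf a}+o(1)\},\qquad f^0e^{t\ell}\asymp|\lambda|^{-d-2(H+t\theta)},\qquad N^{t\theta}\to1.$$
At either endpoint, replacing the value at the origin by an independent $N(0,N^{2H})$ variable, while keeping the increments, costs $o(1)$ in total variation.

Integrate Lemma 3.2 along the path. The image under $P_{H_u}$ and the image of $x+\theta v$ are then within
$$C|u|\varepsilon_{\mathbf a}+o(1) \tag{4.1}$$
in total variation.

Define
$$g=\vartheta(x_0)v_0,\qquad G=(g_i1\{i\in W\}),\qquad U=\delta G,$$
$$\bar U=m^{-1/2}E(U\mid Y),\qquad U^\circ=m^{-1/2}U-\bar U.$$
By (3.2), $EU^2=O(m)$. Since $G_i=v_i$ near $x_i=0$, (3.4) and Lemma 3.2 also give
$$\|\Delta_N-\bar U\|_2\le C\varepsilon_{\mathbf a}+o(1). \tag{4.2}$$
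□

PROOF OF STEP 2. Put $\mathcal B=|G|_Q^2+\sum_{i,j}\partial_iG_j\partial_jG_i$. We have
$$\partial_jU=(QG)_j+\sum_{i\in W}(\eta_i\partial_jg_i-\partial_i\partial_jg_i). \tag{4.3}$$
By Lemma 3.1 and the summability of $Q$, both $\mathcal B/m$ and $\partial_GU/m$ converge in $L^1$ to constant multiples of $L$. By (3.2), both have mean $EU^2/m$. They therefore have the same limit, say $\sigma_1^2L$.

For this step only, replace $v_i$ in $G$ by $v_i\vartheta(v_i/\log N)$. With probability tending to one, this changes nothing near the observed configuration. The derivatives of $G$ are now $O(\log N)$, with boundedly many nonzero entries in each row and column. Hence
$$y=x+\theta G(x)$$
is a diffeomorphism in the coordinates of $W$. With probability tending to one, $y$ and $x+\theta v$ have the same image.

Let $\tilde Z$ be the density, with respect to $P$, of the law of $y$ when $x$ has law $P$. Change of variables gives
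$$\log\tilde Z(y)=\theta G^T\eta+\tfrac12\theta^2|G|_Q^2-\log\det\{\mathrm{Id}+\theta(\partial_jG_i)\}.$$
Only sites with $|x_i|\le3$ contribute, and there are $O_p(m)$ of them. Also $\max_W|\eta_i|=O_p(\log N)$. Taylor's theorem therefore gives
$$\log\tilde Z(y)=\theta U(x)+\tfrac12\theta^2\mathcal B(x)+o_p(1), \tag{4.4}$$
$$\theta U(y)=\theta U(x)+\theta^2\partial_GU(x)+o_p(1).$$
The remainders are $O_p(|\theta|^3m\log^CN)$. The same bound holds for the changes in $\theta^2\mathcal B$ and $\theta^2\partial_GU$ between $x$ and $y$. Since $|y-x|_\infty=O(|\theta|\log N)$, these estimates hold whichever of $x$ and $y$ has law $P$.

Giving $y$ the law $P$, we obtain
$$\log\tilde Z=u(\bar U+U^\circ)-\tfrac12u^2\sigma_1^2L_N+o_p(1). \tag{4.5}$$
Giving $x$ the law $P$ in (4.4) shows that $\log\tilde Z$ is tight under $\tilde Z\,dP$. Thus $\tilde Z$ is uniformly integrable under $P$. □

PROOF OF STEP 3. We show that for every $\varepsilon>0$ there is $h\in\mathcal H$ with
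$$\limsup_N\|U^\circ-m^{-1/2}\delta F^h\|_2\le\varepsilon. \tag{4.6}$$

Multiply $g$ by cutoffs $\vartheta(x_k/T)\vartheta(\eta_k/T)$ to obtain $g'\in\mathcal T$. For large $T$, the quantity $\|g-g'\|^2+\sum_k\|\partial_k(g-g')\|^2$ is as small as we wish. Let $W'$ be the set of sites at distance at least $\sqrt N$ from $W^c$. Put
$$\psi=\eta_0g'-\partial_0g'\in\mathcal T,\qquad U'=\sum_{i\in W'}\psi_i.$$
By (3.2), we can arrange that $\limsup m^{-1/2}\|U-U'\|_2\le\varepsilon$.

The chain rule gives a finite set $A$ and functions $\psi^k,\tilde\psi^k\in\mathcal T$, with index set $A$, such that
$$\partial_FU'=\sum_{i\in W'}\sum_{k\in A}\{\psi_i^kF_{i+k}+\tilde\psi_i^k(QF)_{i+k}\}.$$
Replace $Q$ by $R^2$, using (3.8). Then multiply each $\tilde\psi^k$ by cutoffs at all sites in the range of $R^2$ around $k$. By the Cauchy–Schwarz inequality, both operations change the expectation by an arbitrarily small multiple of $\{m\mathcal E_N(F)\}^{1/2}$.

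Every coefficient of $F_j$ is now bounded and vanishes unless $j$ is pinned, for some fixed pinning constant. Collecting terms and discarding a boundary layer, we obtain $c\in\mathcal C$ such that, for large $N$ and every admissible $F$,
$$\Big|E\partial_FU'-E\sum_{j\in W}c_jF_j\Big|\le\varepsilon\{m\mathcal E_N(F)\}^{1/2}.$$

Put $z=\bar L^{1/2}\|c\|_*$. Lemmas 3.3 and 3.4 give
$$\limsup m^{-1}E\operatorname{var}(U'\mid Y)\le(z+\varepsilon)^2.$$
For $h\in\mathcal H$, (3.5), (3.6) and Lemma 3.1 give $E(\delta F^h\mid Y)=0$ and
$$\liminf m^{-1}E(U'\delta F^h)\ge\bar L\mu(ch)-\varepsilon\{\bar L\mathcal E(h)\}^{1/2},$$
$$\limsup m^{-1}E(\delta F^h)^2\le\bar L\mathcal E(h).$$
These two inequalities imply that $z\le\varepsilon+\limsup m^{-1/2}\|U'\|_2$. So $z$ is bounded independently of $\varepsilon\le1$.

Choose $h$ with $\bar L\mathcal E(h)=z^2$ and $\bar L\mu(ch)\ge z^2-\varepsilon$. Expanding the square yields
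$$\limsup m^{-1}\|U'-E(U'\mid Y)-\delta F^h\|_2^2\le(z+\varepsilon)^2-2(z^2-\varepsilon-\varepsilon z)+z^2\le C\varepsilon.$$
As $\varepsilon$ is arbitrary, (4.6) follows. □

PROOF OF STEP 4. For $h$ as in (4.6), (4.3) and Lemma 3.1 give a constant $c_h$ such that
$$m^{-1}\partial_{F^h}U\to c_hL\quad\text{in }L^1.$$
By (3.5) and (4.6), $\limsup|E(U^\circ)^2-c_h\bar L|\le C\varepsilon$. Hence $E(U^\circ)^2$ converges, say to $\sigma_2^2\bar L$, and $c_h\to\sigma_2^2$ as $\varepsilon\to0$.

Let $\Psi$ be a bounded smooth function, with bounded derivatives, of finitely many values of $X$ in the cube. Let $\Psi_N$ use the nearest grid points instead, and put
$$\chi_N(t)=E(\Psi_Ne^{\mathrm itU^\circ}\mid Y).$$
In the derivative $\chi_N'(t)$, replace the factor $U^\circ$ by $m^{-1/2}\delta F^h$ and apply (3.5). The variable $\bar U$ is constant given $Y$, and $E|\partial_{F^h}\Psi_N|=O(1)$. Letting $N\to\infty$ and then $\varepsilon\to0$, we get
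$$E|\chi_N'(t)+t\sigma_2^2L_N\chi_N(t)|\to0,$$
uniformly for bounded $t$. Solving this linear equation gives
$$\chi_N(t)=E(\Psi_N\mid Y)\exp(-\tfrac12t^2\sigma_2^2L_N)+o_p(1). \tag{4.7}$$
□

PROOF OF STEP 5. Put $I_{\mathbf a}=\sigma_1^2-\sigma_2^2$, so that $E\bar U^2\to I_{\mathbf a}\bar L$. The variables $\bar U$ and $L_N$ are tight and determined by $Y$. Apply (4.5) and (4.7) to $\min(\tilde Z,M)$, and let $M\to\infty$ using uniform integrability. This gives
$$E(\Psi_N\tilde Z\mid Y)=E(\Psi_N\mid Y)\exp(u\bar U-\tfrac12u^2I_{\mathbf a}L_N)+o_p(1). \tag{4.8}$$
With $\Psi=1$, (4.8) is an expansion of $Z^{\mathbf a}=E(\tilde Z\mid Y)$, the likelihood ratio of the perturbed image.

For general $\Psi$, (4.8) and uniform integrability give
$$E(\Psi Z^{\mathbf a})=E(\Psi_N\tilde Z)+o(1)=E\Psi+o(1).$$
The last equality holds because the map in Step 2 moves every coordinate by $o(1)$. Thus any subsequential limit $(\Delta,X)$ of $(\bar U,X)$ satisfies
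$$E\{\exp(u\Delta-\tfrac12u^2I_{\mathbf a}L)\mid X\}=1\qquad\text{for all }u.$$
It follows that $\bar U\to(I_{\mathbf a}L)^{1/2}\mathcal N$ stably.

Now let $\varepsilon_{\mathbf a}\to0$. By (4.2), the constants $I_{\mathbf a}$ converge to some $I\in[0,\infty)$, and both assertions about $\Delta_N$ follow. By (4.1),
$$\limsup_NE|Z_N(u)-Z^{\mathbf a}|\le C|u|\varepsilon_{\mathbf a},$$
which proves the expansion for each $u$. Lemma 3.2 bounds $E\{\partial_uZ_N(u)^{1/2}\}^2$ for bounded $u$. Hence $Z_N^{1/2}$ is tight in $C[-c,c]$, and the expansion is locally uniform. □

PROOF OF STEP 6. Given $\varepsilon>0$, we construct events $E_N$, determined by $Y$, and constants $u_0\ge1$ and $C$ such that
$$\limsup_NP(\{L>0\}\setminus E_N)\le\varepsilon \tag{4.9}$$
and, whenever $H_u\in\Theta$ and $|u|\ge u_0$,
$$\max(1,N^{H-H_u})\,P_{H_u}(E_N)\le C|u|^{-4}. \tag{4.10}$$

Put $\varepsilon_0=\min\{H/3,(d-H)/4\}$. For $H'\ge H-\varepsilon_0$, only the first factor of $\Pi_{H'}(2^H)$ can vanish, so
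$$|\Pi_{H'}(2^H)|\ge c|H'-H|.$$
By Lemmas 3.1 and 3.5, uniformly in $H'$,
$$\mathcal G_\Gamma(H')=m(2/\pi)^{1/2}L(\Gamma)\Pi_{H'}(2^H)+o_p(m)|H'-H|+O_p(\sqrt m).$$
Let $A_\Gamma$ be the event that $|\mathcal G_\Gamma(H_u)|\ge c_0\sqrt m\,|u|$ for all $H_u\in\Theta$ with $H_u\ge H-\varepsilon_0$ and $|u|\ge u_0$. Taking $c_0$ small and then $u_0$ large makes $\limsup P(\{L(\Gamma)>0\}\setminus A_\Gamma)$ arbitrarily small.

Partition the unit cube into cubes of side $r_0$. By Lemma 3.1, $E\sum L(\Gamma)^2\le Cr_0^{d-H}$. So, for small $r_0$, on $\{L>0\}$ and outside probability $\varepsilon/2$, there are twenty pairwise nonadjacent cubes with positive local time. Refine the partition until Lemma 3.6 applies with $n=20$. Each of the twenty cubes contains a refined cube with positive local time.

Let $K=\lfloor m^{1/(2d+1)}\rfloor$. Define $E_N$ by two requirements:

- $A_\Gamma$ occurs for some twenty refined cubes at mutual distances at least $r_0$;
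- $V_K\ge K^{H-\varepsilon_0/2}(V_1+m)$.

By Lemma 3.1, the second requirement holds with probability tending to one on $\{L>0\}$. This gives (4.9).

Suppose that $H_u\ge H-\varepsilon_0$ and $|u|\ge u_0$. Then $N^{H-H_u}\le C|u|$, as is seen by treating $|H_u-H|\le1/\log N$ separately. By Lemma 3.5 and Chebyshev's inequality,
$$N^{-H_u}\mu_{H_u}(A_\Gamma)\le CN^{H-H_u}u^{-2}\le C|u|^{-1}.$$
Lemma 3.6 and a finite union bound give $P_{H_u}(E_N)\le C|u|^{-5}$, and hence (4.10).

If $H_u<H-\varepsilon_0$, Lemma 3.7 shows that the probability of the second requirement decays faster than every power of $N$. Since $|u|\le\sqrt m$, (4.10) again holds.

If $I$ were zero, Step 5 would give $Z_N(u)\to1$ in probability, and hence in $L^1$. Then $P_{H_u}(E_N)-P(E_N)\to0$ for every $u$. For $\varepsilon<P(L>0)$ and large $u$, this contradicts (4.9) and (4.10). Theorem A is proved. □

PROOF OF THEOREM B. By the Cauchy–Schwarz inequality, Lemma 3.2 and (4.10),
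$$E\{1_{E_N}|Z_N'(u)|\}\le C\{N^{H-H_u}P_{H_u}(E_N)\}^{1/2}\le Cu^{-2}$$
for $|u|\ge u_0$. Restricting $u$ to $H_u\in\Theta$, we obtain for $c\ge u_0$
$$E\Big\{1_{E_N}\sup_{|u|\ge c}Z_N(u)\Big\}\le\frac Cc,\qquad E\Big\{1_{E_N}\int_{|u|\ge c}Z_N(u)\,du\Big\}\le\frac C{c^3}. \tag{4.11}$$

Since $Z_N(0)=1$, the first bound and (4.9) show that $\sqrt m(\hat H-H)$ is tight on $\{L>0\}$. On that event, the locally uniform expansion in Theorem A gives
$$\sqrt m(\hat H-H)=\frac{\Delta_N}{IL}+o_p(1),\qquad2\log\frac{\Lambda_N(\hat H)}{\Lambda_N(H)}=\frac{\Delta_N^2}{IL}+o_p(1). \tag{4.12}$$
The same expansion gives the normal shape of the posterior for bounded $u$, and the second bound in (4.11) controls its tails. This proves (i).

Stable convergence and convergence in probability are preserved by an absolutely continuous change of measure. This proves (ii).

For (iii), let $\Delta=(IL)^{1/2}\mathcal N$ and $Z(u)=\exp(u\Delta-u^2IL/2)$. Let $\nu$ be the $N(0,M)$ law. The supremum in (iii) is at least
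$$E\Big[1\{L_N>l\}\inf_t\int_{-c}^c\varrho\{(IL_N)^{1/2}(t-u)\}Z_N(u)\,\nu(du)\Big].$$
Apply Theorem A and Fatou's lemma, and let $c\to\infty$. The measure $Z(u)\nu(du)$ is a multiple of a normal law with precision $IL+1/M$, and $E\{Z(u)\mid L\}=1$. Anderson's inequality gives the lower bound
$$E\Big[1\{L>l\}\,\varrho\Big\{\mathcal N\Big(\frac{IL}{IL+1/M}\Big)^{1/2}\Big\}\Big].$$
Letting $M\to\infty$ proves the inequality in (iii).

Finally, let $u_N\to u$. The variables $Z_N(u_N)$ are uniformly integrable, because they and their limit have mean one. By (4.12), the risk of $\hat H$ at $H_{u_N}$ converges to
$$E\big[1\{L>l\}Z(u)\varrho\{\mathcal N-u(IL)^{1/2}\}\big]=P(L>l)E\varrho(\mathcal N).$$
This proves equality for $\hat H$. □

## APPENDIX: INEQUALITIES ON THE LATTICE

Fix a nonnegative $\rho\in C_c^\infty((-1,1)^d)$ whose integer translates sum to one. For a scale $K$ and $b\in\mathbf Z^d$, put
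$$\rho_b(i)=\rho(i/K-b),\qquad\Box_b=(Kb+[-K,K]^d)\cap\mathbf Z^d.$$
Let $F\in\ell^2(\mathbf Z^d)$, and let $D^rF$ be the array of its differences of order $r$. Since $q\asymp|\lambda|^{2s}$,
$$|F|_Q^2\le CK^{-2s}(|F|^2+K^{2p}|D^pF|^2). \tag{A.1}$$

*Polynomial approximation.* Let $o_b(F)$ be the uniform distance on $\Box_b$ from $F$ to the polynomials of degree less than $p$. Then
$$\sum_{K\text{ dyadic}}K^{-2H}\sum_bo_b(F)^2\le C|F|_Q^2. \tag{A.2}$$
This is a lattice form of an inequality of Dorronsoro (1985).

To prove it, split $F$ into band-limited pieces $F^\omega$ with $|\lambda|\asymp\omega$, $\omega$ dyadic. Sobolev's inequality gives
$$\sum_b\sup_{\Box_b}|F^\omega|^2\le C\max(\omega,K^{-1})^d|F^\omega|^2,$$
and similarly for derivatives of the band-limited extension. Use the zero polynomial when $K\omega\ge1$, and the Taylor polynomial otherwise. This yields
$$K^{-H}\Big\{\sum_bo_b(F^\omega)^2\Big\}^{1/2}\le C\min\{(K\omega)^{-H},(K\omega)^{p-s}\}\,\omega^s|F^\omega|.$$
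Young's convolution inequality now gives (A.2).

*Cutoffs.* For large $K$ and any numbers $\zeta_b\in[0,1]$, the function $\chi=\sum_b\zeta_b\rho_b$ satisfies
$$|\chi F|_Q^2\le C|F|_Q^2+CK^{-2s}\sum_b\zeta_b^2\sum_{i\in\Box_b}F_i^2. \tag{A.3}$$
Split $F=F^{\rm lo}+F^{\rm hi}$ at frequency $1/K$. By Leibniz's rule, multiplication by $\chi$ is bounded for the squared norm $\int(1+K|\lambda|)^{2t}|\hat F|^2$ when $t=0$ or $t=p$. By interpolation it is bounded when $t=s$. Hence $|\chi F^{\rm hi}|_Q\le C|F|_Q$.

For $F^{\rm lo}$, use (A.1), Leibniz's rule and the local interpolation inequality
$$\sum_{r\le p}K^{2r}|D^rF^{\rm lo}|_{\Box_b}^2\le C\big(|F^{\rm lo}|_{\Box_b}^2+K^{2p}|D^pF^{\rm lo}|_{\Box_b}^2\big),$$
in which only differences within the box are counted. Since
$$|F^{\rm hi}|^2+K^{2p}|D^pF^{\rm lo}|^2\le CK^{2s}|F|_Q^2,$$
inequality (A.3) follows.

*Sets which determine polynomials.* Fix $\gamma\in(d-1,d-H)$. For $\mathcal P_b\subset\Box_b$, define
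$$n_b=K^{H-d}|\mathcal P_b|,\qquad e_b=K^{2(H-d)}\sum_{i,j\in\mathcal P_b}\Big(\frac K{1+|i-j|}\Big)^\gamma. \tag{A.4}$$
If $n_b\ge\varepsilon$, $e_b\le1/\varepsilon$ and $K\ge K_\varepsilon$, then every polynomial $\psi$ of degree less than $p$ satisfies
$$\max_{\Box_b}|\psi|\le C_\varepsilon\max_{\mathcal P_b}|\psi|. \tag{A.5}$$
Otherwise, rescale a sequence of counterexamples with $K\to\infty$ to $[-1,1]^d$. Along a subsequence, the normalized polynomials converge to a nonzero polynomial. The uniform measures on the sets converge to a probability measure on its zero set, with Riesz $\gamma$-energy at most $\varepsilon^{-3}$. This is impossible, because that zero set has Hausdorff dimension at most $d-1<\gamma$.

## REFERENCES

Brouste, A. and Fukasawa, M. (2018). Local asymptotic normality property for fractional Gaussian noise under high-frequency observations. *Ann. Statist.* **46**.

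Castruccio, S. (2026). Efficient estimation for Gaussian fields under infill asymptotics: a unified theory. arXiv:2612.19977.

Chan, G. and Wood, A. T. A. (2004). Estimation of fractal dimension for a class of non-Gaussian stationary processes and fields. *Ann. Statist.* **32**.

Chen, W.-K., Dafnis, N. and Paouris, G. (2015). Improved Hölder and reverse Hölder inequalities for Gaussian random vectors. *Adv. Math.* **280**.

Cordero-Erausquin, D., Fradelizi, M. and Maurey, B. (2004). The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. *J. Funct. Anal.* **214**.

De Oliveira, V. (2000). Bayesian prediction of clipped Gaussian random fields. *Comput. Statist. Data Anal.* **34**.

Dorronsoro, J. R. (1985). A characterization of potential spaces. *Proc. Amer. Math. Soc.* **95**.

Feuerverger, A., Hall, P. and Wood, A. T. A. (1994). Estimation of fractal index and fractal dimension of a Gaussian process by counting the number of level crossings. *J. Time Ser. Anal.* **15**.

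Gneiting, T., Ševčíková, H. and Percival, D. B. (2012). Estimators of fractal dimension: assessing the roughness of time series and spatial data. *Statist. Sci.* **27**.

Hall, P. and Wood, A. T. A. (1993). On the performance of box-counting estimators of fractal dimension. *Biometrika* **80**.

Heagerty, P. J. and Lele, S. R. (1998). A composite likelihood approach to binary spatial data. *J. Amer. Statist. Assoc.* **93**.

Helffer, B. and Sjöstrand, J. (1994). On the correlation for Kac-like models in the convex case. *J. Statist. Phys.* **74**.

Ibragimov, I. A. and Has'minskii, R. Z. (1981). *Statistical Estimation: Asymptotic Theory*. Springer.

Istas, J. and Lang, G. (1997). Quadratic variations and estimation of the local Hölder index of a Gaussian process. *Ann. Inst. H. Poincaré Probab. Statist.* **33**.

Jaramillo, A., Nourdin, I. and Peccati, G. (2019). Approximation of fractional local times: zero energy and derivatives. arXiv:1903.08683.

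Kedem, B. (1980). *Binary Time Series*. Dekker.

Kent, J. T. and Wood, A. T. A. (1997). Estimating the fractal dimension of a locally self-similar Gaussian process by using increments. *J. Roy. Statist. Soc. Ser. B* **59**.

Le Cam, L. and Yang, G. L. (1988). On the preservation of local asymptotic normality under information loss. *Ann. Statist.* **16**.

Naddaf, A. and Spencer, T. (1997). On homogenization and scaling limit of some gradient perturbations of a massless free field. *Comm. Math. Phys.* **183**.

Nourdin, I. and Nualart, D. (2010). Central limit theorems for multiple Skorokhod integrals. *J. Theoret. Probab.* **23**.

Podolskij, M. and Rosenbaum, M. (2017). Asymptotic behavior of local times related statistics for fractional Brownian motion. arXiv:1710.08208.

Simas, A. B. and Wallin, J. (2026). Local asymptotic normality for spectral-tail likelihoods under fixed-domain sampling. arXiv:2610.09105.

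Stein, M. L. (2004). Equivalence of Gaussian measures for some nonstationary random fields. *J. Statist. Plann. Inference* **123**.

Varadhan, S. R. S. (1993). Nonlinear diffusion limit for a system with nearest neighbor interactions II. In *Asymptotic Problems in Probability Theory: Stochastic Models and Diffusions on Fractals*. Longman.
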